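# Fourier interpolation without a frequency gap: near-linear time and sparsity, high precision, and the optimal constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We recover a sum of k exponentials with arbitrary real frequencies from point samples on an interval, under adversarial L² noise g. The error is at most (1+ε)‖g‖ + δ‖x\*‖. The number of samples, the running time and the number of real frequencies in the output are all nearly linear in k and polylogarithmic in 1/δ. The same holds for multiband signals with unknown bands. It also holds in every fixed dimension if the output may have complex frequencies.

## 1. The problem and the result

Fix d ≥ 1, and let ‖·‖ be the L² norm on [0,1]^d. We may query x = x\* + g at points of our choice. The noise g is an arbitrary L² function, fixed in advance. The parameters k ≥ 2 and F ≥ 1 are known, and x\* belongs to one of two classes.

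- **Tones.** $x^*(t)=\sum_{j=1}^k v_je^{i\lambda_j\cdot t}$ with $\lambda_j\in[-F,F]^d$. No separation is assumed. Put M = ‖x\*‖.
- **Bands.** $x^*(t)=\int e^{i\xi\cdot t}d\mu(\xi)$, where μ is a complex measure on $[-F,F]^d$ supported in k unknown unit cubes. Let M be its total variation ‖μ‖.

The *Fourier interpolation problem* of Chen, Kane, Price and Song [CKPS] concerns tones with d = 1. It asks for a sum x♯ of few exponentials with real frequencies such that ‖x♯ − x\*‖ ≤ A‖g‖ + δ‖x\*‖.

### Previous results

The table omits logarithmic factors, and ω is the matrix multiplication exponent.

| Source | Samples | Time | Output |
|---|---|---|---|
| [CKPS] | k⁵¹ | k^{10ω+40} | k¹⁰ real frequencies |
| [SSWZ] | k⁴ | k^{4ω} | k⁴ real frequencies |
| [CCSW1] with [Zh] | k³ | k^{3ω} | modulated polynomials, k³ coefficients |
| [CCSW2], constant δ | k | k | sparse in a Haar–Fourier basis |
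| [CCSW2], constant δ | k | k^{O(k)} | exactly k real frequencies |
| **This paper** | **k** | **k** | **k real frequencies, up to logarithms** |

Cai, Chen, Shao and Wang [CCSW2] first reached near-linear samples and time, by a reduction to the discrete sparse Fourier transform. Their fast algorithm does not return a Fourier-sparse signal. It rests on approximations whose sparsity is polynomial in 1/δ.

For the constant A, [CLSY] gives 3+√2+ε, and [SSWZ] reports about 1+√2 for an earlier, slower algorithm. For d ≥ 2, the algorithms of [JLS, Ch] assume a frequency gap, and [Ch] raises the gap-free problem.

For unknown bands with d = 1, [CCSW2] takes cubic time and assumes that almost all the signal's energy lies in the observation window. That paper asks how this assumption can be relaxed, and gives a conditional relaxation.

### The result

**Theorem 1.** Fix d, and let ε, δ, ρ ∈ (0,1/2). Put L = log(k/δ) + 1/ε. For tones and for bands, there is a randomized algorithm that uses

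$$k\,\bigl(L+\log(F/\rho)\bigr)^{O(1)}$$

nonadaptive samples and arithmetic operations. It returns $x^\sharp(t)=\sum_j c_je^{iz_j\cdot t}$, with $kL^{O(1)}$ terms and $z_j\in\mathbb C^d$, such that with probability at least 1−ρ,

$$\|x^\sharp-x^*\|\le(1+\varepsilon)\|g\|+\delta M .$$

**For d = 1, all the $z_j$ are real.**

The following points are new.

1. Near-linear Fourier sparsity is achieved in polynomial time, and in fact in near-linear time.
2. Near-linear cost in k is combined with polylogarithmic cost in 1/δ.
3. The constant is optimal. An observed pure tone may be all signal or all noise, which forces A ≥ 1−δ.
4. The near-linear sample and time bounds hold in every fixed dimension.
5. Bands are handled in near-linear time, without energy concentration.

For the last point, let x\* ∈ L²(ℝ) have spectrum in m intervals of total length B. Then k = O(m+B) and M ≤ √B‖x\*‖_{L²(ℝ)}. If only a fraction γ of the energy lies in the window, relative error δ therefore costs only an extra factor polylog(1/γ).

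We count exact arithmetic operations, elementary functions and uniform random draws at unit cost. We make no claim about bit complexity. The output has more than k terms, and its frequencies need not lie in [−F,F].

### Method

The starting point is the idea of Davenport and Wakin [DW]. On a finite window, a multiband signal is block-sparse, up to a tiny error, in a fixed dictionary of modulated functions concentrated in time and frequency. Finite-dimensional sparse recovery then applies.

Clustered tones obstruct this idea, because their amplitudes can be arbitrarily large compared with ‖x\*‖. We remove the obstruction in two ways.

- Away from the boundary, tones are multiband signals of controlled mass (Section 4). This yields Theorem 1 with complex frequencies (Sections 5–6).
- For d = 1, tones are controlled superpositions of damped exponentials, with about k/√y blocks at damping rate y (Section 3). Each such exponential costs about √y real frequencies. Section 7 finds a representation of this total cost from noisy data.

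## 2. Conventions and windows

Constants C, c > 0 depend only on d. Put n = ⌈C₀L⌉, where C₀ is a sufficiently large constant. Let N be the least power of two with N ≥ 2ⁿF.

A quantity is **negligible** if it is at most $(kn)^Ce^{-cn}(M+\|g\|)$, with C and c independent of C₀. It suffices to achieve error (1+C/n)‖g‖ plus a negligible term.

Call φ *Gevrey* if $|\varphi^{(m)}|\le C^{m+1}(m!)^2$ for all m. This class is closed under products and under composition with analytic functions. If φ has compact support, integration by parts gives

$$|\hat\varphi(\xi)|\le Ce^{-c\sqrt{|\xi|}}.\tag{1}$$

The same bound holds for the Fourier coefficients of a periodic Gevrey function. As in [Is], such windows serve in place of prolate functions.

Let ϑ(s) = e^{−1/s}/(e^{−1/s}+e^{−1/(1−s)}) on (0,1), extended by 0 to the left and by 1 to the right. Define the Gevrey functions

$$\sigma(t)=\cos\bigl(\tfrac\pi2\vartheta(5t-2)\bigr),\qquad w(t)=\sigma(t)\sigma(1-2t).$$

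Then σ = 1 for t ≤ 2/5, σ = 0 for t ≥ 3/5, and supp w ⊂ [1/5,3/5]. Moreover,

$$\sigma(t)^2+\sigma(1-t)^2=1,\qquad w(t)^2=\sigma(t)^2-\sigma(2t)^2.\tag{2}$$

In d variables we write w(t) = ∏ w(tᵢ).

**Lemma 2.** Let φ be a fixed Gevrey function vanishing on [1,∞). One can compute, in time $n^{O(1)}$, coefficients with $\sum|b_l|\le C^{n^3}$ such that

$$\Bigl|\varphi(t)-\sum_{n<l\le2n^3}b_le^{-lt}\Bigr|\le e^{-n}e^{-(n+1)t}\qquad(t\ge0).$$

*Proof.* The function ψ(u) = φ(−log u)u^{−n−1} vanishes for u ≤ 1/e. Cauchy's estimates for u^{−n−1} give $|\psi^{(m)}|\le C^{n+m}(m!)^2$ on [0,1]. Its Chebyshev coefficients are therefore at most $C^ne^{-c\sqrt m}$, and its Chebyshev interpolant of degree n³ has error at most e^{−n}. A polynomial of degree n³ bounded by Cⁿ on [0,1] has absolute coefficient sum at most $C^{n^3}$. Substitute u = e^{−t}. ∎

## 3. A representation of exponential sums

A *Whitney square* of side y ∈ 2^ℤ is a set [py,(p+1)y] × [y,2y] ⊂ ℂ, with p ∈ ℤ. Its *base* is [py,(p+1)y]. The *cells* are the Whitney squares of side at least 1, together with the unit squares [p,p+1] × [0,1]. They tile the closed upper half-plane.

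**Proposition 3.** Let d = 1, let x be a sum of k tones, and put K = Ck log²k. There is a family of cells, with at most K/√y cells of each side y, and there are measures μ₀, μ₁ on their union, such that

$$x(t)=\int e^{izt}d\mu_0(z)+\int e^{i\bar z(t-1)}d\mu_1(z),\qquad \|\mu_0\|+\|\mu_1\|\le CK^2\|x\|.\tag{3}$$

The cells lie in |z| ≤ F + CK².

*Proof.* Put $R(z)=\sum_jv_j/(z-\lambda_j)$ and ℓ = 3 log(4k).

**Step 1: a pointwise bound.** We claim that

$$\sum_j|z-\lambda_j|^{-1}\le1/\ell\quad\Longrightarrow\quad|R(z)|\le2\|x\|\max(1,e^{\operatorname{Im}z}).\tag{4}$$

Set

$$h_j=\min\Bigl(\frac{\pi}{|\operatorname{Re}z-\lambda_j|},\frac{\log4k}{|\operatorname{Im}z|}\Bigr)\le\frac{\ell}{|z-\lambda_j|}.$$

Let ν be the convolution of the k measures $\delta_0-e^{-i\lambda_jh_j}\delta_{h_j}$. It is supported in [0,1] and annihilates every $e^{i\lambda_jt}$.

Each number $q_j=e^{i(z-\lambda_j)h_j}$ is either negative real or has modulus $(4k)^{\pm1}$. Hence |1−qⱼ| ≥ (1−1/(2k))(1+|qⱼ|), and

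$$\Bigl|\int e^{izt}d\nu\Bigr|=\prod_j|1-q_j|\ge\frac12\int|e^{izt}|\,d|\nu|.$$

Direct integration gives

$$\sum_j\frac{v_je^{i\lambda_jt}}{z-\lambda_j}=e^{izt}\Bigl(R(z)-i\int_0^tx(s)e^{-izs}ds\Bigr).\tag{5}$$

Integrating (5) against ν makes the left side vanish. Thus $|R(z)|\le2\max_{0\le t\le1}|\int_0^tx(s)e^{-izs}ds|$, which proves (4).

**Step 2: Cartan's covering argument.** Put a = ℓ(1+log k). Call an interval (c−am, c+am), with integer 1 ≤ m ≤ k, *dense* if it contains at least m frequencies.

If the hypothesis of (4) fails at z, then for some m the m-th nearest frequency is at distance less than am from z. So z lies in the open disc having some dense interval as diameter.

Choose disjoint dense intervals greedily, longest first. Their parameters satisfy Σmᵢ ≤ k. Every dense interval meets a chosen one that is at least as long. Therefore the hypothesis of (4) holds outside the open discs with the chosen real centres cᵢ and radii rᵢ = 3amᵢ. Here rᵢ ≥ 1, Σrᵢ ≤ 3ak and |cᵢ| ≤ F+ak.

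**Step 3: the maximum principle.** Define

$$G(z)=\sum_i\frac{r_i^2}{|z-c_i|^2},\qquad\Theta(z)=\exp\Bigl(-i\sum_i\frac{r_i^2}{z-c_i}\Bigr).$$

Then $|\Theta(z)|=e^{-G(z)\operatorname{Im}z}$. Consider the upper half-plane with the closed discs removed. On its boundary, (4) gives |RΘ| ≤ 2‖x‖, because G ≥ 1 on the circles. Also RΘ → 0 at infinity. So the bound holds throughout the region.

The set

$$U=\{z:\operatorname{Im}z\ge0,\ \max(1,\operatorname{Im}z)\,G(z)\ge1\}$$

contains the closed upper half-discs. Consequently,

$$|R(z)|\le2e\|x\|\qquad(\operatorname{Im}z\ge0,\ z\notin U).\tag{6}$$

**Step 4: counting cells.** Take all cells that meet U. Such a cell Q of side y satisfies

$$1\le\sum_i\min\bigl(1,\,2yr_i^2/\operatorname{dist}(Q,c_i)^2\bigr).$$

For every b > 0 we have $\sum_{m\in\mathbb Z}\min(1,b^2/(1+m^2))\le Cb$. So the i-th term, summed over all Whitney squares of side y, is at most Crᵢ/√y. Summed over the bottom row it is at most Crᵢ, since rᵢ ≥ 1.

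This gives the bound K/√y. In particular all sides are at most K², and the perimeters sum to at most CK². Every z ∈ U is within $(\sum r_i)\sqrt{\max(1,\operatorname{Im}z)}$ of some cᵢ, which gives the claimed location.

**Step 5: the contour.** Orient the boundary of the union of these cells positively. It consists of a part E on the real axis and a part Γ disjoint from U. Let Γ⁻ be the reflection of Γ, oriented so that Γ+Γ⁻ winds once around every λⱼ. The residue theorem gives

$$2\pi i\,x(t)=\int_{\Gamma+\Gamma^-}R(z)e^{izt}dz.$$

By (5) at t = 1, we have $R=iX+e^{-iz}R_1$, where

$$X(z)=\int_0^1x(s)e^{-izs}ds,\qquad R_1(z)=\sum_j\frac{v_je^{i\lambda_j}}{z-\lambda_j}.$$

Since X is entire, its contribution on Γ⁻ can be moved to E. Thus

$$x(t)=\frac1{2\pi}\int_EX(\xi)e^{i\xi t}d\xi+\frac1{2\pi i}\int_\Gamma R(z)e^{izt}dz+\frac1{2\pi i}\int_{\Gamma^-}R_1(z)e^{iz(t-1)}dz.$$

On E we have |X| ≤ ‖x‖, and on Γ we have (6). Finally, $\overline{R_1(\bar z)}$ is the function R of the signal $\overline{x(1-t)}$, which has the same frequencies and norm as x. So (6) also bounds R₁ on Γ⁻. This proves (3). ∎

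In particular, on [0,1],

$$|x(t)|\le k^C\|x\|,\qquad|x'(t)|\le k^CF\|x\|.\tag{7}$$

For bands with d = 1, Proposition 3 holds trivially with M in place of ‖x‖: take μ₀ = μ and μ₁ = 0.

## 4. Local sparsity in every dimension

Identify [0,1]^d with the torus. Let Λ = ℤ^d ∩ [−N,N]^d and S = kn^{3d+1}. A trigonometric polynomial is *s-sparse* if it combines at most s of the characters $e^{2\pi im\cdot t}$ with m ∈ Λ.

**Lemma 4.** For x\* in either class, there is an S-sparse q with $\|wx^*-q\|\le(kn)^Ce^{-cn}M$.

*Proof.* **From tones to bands.** We use a continuous version of Ostrovskii's reproducing filter [Os]. Put h = 1/(5n). Let (φₐ) be an orthonormal basis of $\operatorname{span}\{e^{i\lambda_j\cdot t}\}$ in L²([0,h]^d), extended by zero. Define

$$\kappa(u)=h^{-d}\sum_a\int\varphi_a(s+u)\overline{\varphi_a(s)}\,ds,\qquad\text{so that}\qquad\hat\kappa=h^{-d}\sum_a|\hat\varphi_a|^2.$$

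Then supp κ ⊂ [−h,h]^d. Bessel's inequality and Parseval's identity give

$$0\le\hat\kappa\le1,\qquad\hat\kappa(\lambda_j)=1,\qquad\int\hat\kappa\le Ckn^d.$$

So the n-fold convolution power of κ reproduces x\*, and it is supported in [−1/5,1/5]^d. Let X be the Fourier transform of $x^*1_{[0,1]^d}$. For t ∈ supp w,

$$x^*(t)=(2\pi)^{-d}\int\hat\kappa(\xi)^nX(\xi)e^{i\xi\cdot t}d\xi.$$

By Cauchy–Schwarz, $\int\hat\kappa|X|\le C(kn^d)^{1/2}M$. Restricting the integral to $E=\{\hat\kappa\ge1/2\}$ therefore changes it by at most $C2^{-n}(kn^d)^{1/2}M$.

Bernstein's inequality gives $|\partial_i\hat\kappa|\le1$. Hence $\hat\kappa\ge1/4$ on a cube of fixed size about each point of E, and E is covered by Ckn^d unit cubes.

**From bands to sparse polynomials.** In both classes it remains to approximate $w(t)\int e^{i\xi\cdot t}d\mu(\xi)$, where μ has mass at most (kn)^C M and is supported in Ckn^d unit cubes. The m-th Fourier coefficient is $\int\hat w(2\pi m-\xi)\,d\mu(\xi)$.

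Keep those m for which 2πm is within distance n² of supp μ. There are at most S of them. By (1) and Minkowski's inequality, the other coefficients have ℓ² norm at most Ce^{−cn}‖μ‖.

Finally, ‖∇(wx\*)‖ ≤ k^C FM. This is clear for bands, and for tones it follows from (7) on lines parallel to the axes. So discarding the m ∉ Λ costs at most k^C 2^{−n}M. ∎

## 5. Sparse recovery on the torus

We use the standard methods of hashing modulo primes, bit testing and iteration on the residual (compare [Iw, HIKP]). We include the proof because we need continuous noise and a sharp bound on the distance to the noiseless signal.

**Lemma 5.** Let u = q + e, where q is S-sparse and e ∈ L². Put S′ = (n²+1)S. With $S(n+\log(SN/\rho))^{O(1)}$ nonadaptive samples and operations, one can find an S′-sparse p such that, with probability at least 1−ρ,

$$\|p-q\|\le(1+C/n)\|e\|+C\exp(-n)\|q\|.$$

*Proof.* Put D = n²S′, H = ⌈D(n+log DN)³⌉ and τ = exp(−n)/(NH). Given a current S′-sparse p, put

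$$v=u-p,\qquad\nu=\|v\|+\exp(-n)\|p\|,\qquad\Delta=\nu/\sqrt D.$$

We first estimate all $\hat v(m)$, m ∈ Λ, to within Δ.

**One test.** Choose independently and uniformly a prime P ∈ [H,2H], a vector $a\in\mathbb Z_P^d$, a point θ of the torus, and $\xi_0,\dots,\xi_{P-1}\in[-\tau,\tau]^d$. With $t_l=\theta+la/P$, compute

$$Y_b(\theta)=\frac1P\sum_{l=0}^{P-1}\bigl(u(t_l+\xi_l)-p(t_l)\bigr)e^{-2\pi ibl/P}\qquad(b\in\mathbb Z_P).$$

This takes one FFT, since each term of p contributes to just one b. We claim that for each m ∈ Λ,

$$\mathbb E\,\bigl|Y_{m\cdot a}(\theta)-\hat v(m)e^{2\pi im\cdot\theta}\bigr|^2\le C\nu^2\,\frac{\log(H/\tau)}H.\tag{8}$$

Replacing $p(t_l)$ by $p(t_l+\xi_l)$ changes $Y_b$ by at most CNτ√S′‖p‖ ≤ Cν/√H. After this replacement, the variance due to the $\xi_l$, averaged over θ, is at most ‖v‖²/P. The mean over the $\xi_l$ is

$$\sum_{m'\cdot a\equiv b\ (P)}\gamma(m')\hat v(m')e^{2\pi im'\cdot\theta},\qquad\gamma(m')=\prod_i\frac{\sin2\pi\tau m_i'}{2\pi\tau m_i'}.$$

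Here |1−γ(m)| ≤ C/H. If $|m'|_\infty>H/\tau$, then |γ(m′)| ≤ 1/H.

For any other m′ ≠ m, a nonzero coordinate of m′−m has at most log(2H/τ)/log H prime factors in [H,2H]. That interval contains at least cH/log H primes. So m′·a ≡ m·a (mod P) has probability at most C log(H/τ)/H. Parseval's identity in θ now gives (8).

**Location and estimation.** Keep P, a and θ, and also run the test with θ shifted by 2^{−j} in each coordinate, for 1 ≤ j ≤ log₂(4N). By (8) and the choice of H, for a fixed m all these errors are at most Δ/10 with probability at least 0.9.

In that event, if $|\hat v(m)|\ge\Delta$, the ratios of shifted to unshifted values in bucket m·a give each $e^{2\pi im_i/2^j}$ with phase error below π/2. This determines m bit by bit.

Decode every bucket in this way, discard results outside Λ, and repeat O(log(Dn/ρ)) times. The resulting list contains all of the at most D such m. Estimate each listed coefficient by medians of real and imaginary parts over O(log(Hn/ρ)) fresh tests, and estimate the others by zero.

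Adding back $\hat p$, we obtain a vector α with $|\alpha-\hat u|\le\Delta$ on Λ, with failure probability at most ρ/n.

**Update.** Let T index the S′ largest entries of α, and let p′ have coefficients $\alpha_T$. Let T\* be the support of $\hat q$. On T∖T\*, which has at least n²S elements, we have $\hat u=\hat e$. Therefore

$$|\hat u(m)|\le2\Delta+\|e\|/(n\sqrt S)\qquad(m\in\Lambda\setminus T).$$

The coefficient vector of p′−q is $\hat e_{T\cup T^*}+(\alpha-\hat u)_T-\hat u_{T^*\setminus T}$. Hence

$$\|p'-q\|\le(1+\tfrac1n)\|e\|+\tfrac3n\nu\le(1+\tfrac4n)\|e\|+\tfrac6n\|p-q\|+\exp(-n)\|q\|.$$

Start from p = 0 and iterate n times. The sample positions never depend on the data. ∎

## 6. Theorem 1 with complex frequencies

Consider the 2n maps s ↦ 2^{−j}s and s ↦ 1−2^{−j}s, for 0 ≤ j < n. Their products give (2n)^d affine maps χ from the unit cube into itself. Put $w_\chi=w\circ\chi^{-1}$.

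By (2), $\sum_\chi w_\chi^2\le1$, with equality at distance at least 2^{−n} from the boundary. The norm of x\* on the remaining boundary layer is negligible. This is clear for bands, and follows from (7) on lines for tones.

Each x\*∘χ belongs to the same class as x\*, and its parameter $M_\chi$ satisfies $|\det\chi|^{1/2}M_\chi\le M$. By Lemma 4, we may apply Lemma 5 to w·(x∘χ), with failure probability ρ/(2n)^d. Call the result $p_\chi$.

On the box χ([0,1]^d), the error $E_\chi=p_\chi\circ\chi^{-1}-w_\chi x^*$ satisfies

$$\|E_\chi\|\le(1+C/n)\|w_\chi g\|+\text{negligible}.$$

Extend $E_\chi$ by zero, and set

$$x_1=\sum_\chi w_\chi\cdot(p_\chi\circ\chi^{-1}).$$

Pointwise, $|\sum w_\chi E_\chi|^2\le\sum|E_\chi|^2$. Also $\sum\|w_\chi g\|^2\le\|g\|^2$. Therefore

$$\|x_1-x^*\|\le(1+C/n)\|g\|+\text{negligible}.\tag{9}$$

Now replace each one-dimensional factor w by its approximation from Lemma 2. The change is negligible, because

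$$|\det\chi|^{1/2}\sup|p_\chi|\le C\sqrt{S'}\,(M+\|g\|).$$

The result is a sum of $kn^{O(1)}$ exponentials. This proves Theorem 1 apart from its last sentence.

## 7. Real frequencies

From now on d = 1, and the algorithm is deterministic and takes no further samples. The sum just constructed may contain about k exponentials at every damping rate, so converting it term by term would be too expensive. We first compress it.

We repeatedly divide out Blaschke factors, as in the adaptive Fourier decomposition of Qian and Wang [QW]. The new ingredients are a rule for selecting many factors at once and a proof of geometric progress.

### 7.1 Hardy space notation

In Sections 7.1–7.5, norms are in L²(0,∞). For Im z > 0 put $e_z(t)=e^{izt}$, so that $\|e_z\|^2=1/(2\operatorname{Im}z)$.

The map $f\mapsto\tilde f(\zeta)=\int_0^\infty e^{i\zeta t}\overline{f(t)}\,dt$ is a bijection onto the Hardy space H² of the upper half-plane. It satisfies $\int_{\mathbb R}|\tilde f|^2=2\pi\|f\|^2$ and $\tilde e_z(\zeta)=i/(\zeta-\bar z)$.

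For a finite multiset Z in the upper half-plane, put

$$b_z(\zeta)=\frac{\zeta-z}{\zeta-\bar z},\qquad B_Z=\prod_{z\in Z}b_z.$$

We use the standard orthogonal decomposition of H² into $B_ZH^2$ and the space of functions $Q(\zeta)/\prod_{z\in Z}(\zeta-\bar z)$ with deg Q < |Z|. It defines operators $P_Z$ and $A_Z$ by

$$\tilde f=\widetilde{P_Zf}+B_Z\,\widetilde{A_Zf}.\tag{10}$$

The operator $P_Z$ is an orthogonal projection. If the points of Z are distinct, its range is $\operatorname{span}\{e_z:z\in Z\}$. The operator $A_Z$ corresponds to the adjoint of multiplication by $B_Z$. Hence

$$\|A_Zf\|=\|f-P_Zf\|,\qquad A_ZA_{Z'}=A_{Z\sqcup Z'},\qquad A_Ze_\zeta=B_Z(\zeta)e_\zeta.$$

If z and ζ lie in the same Whitney square, then

$$|b_z(\zeta)|^2\le1/2.\tag{11}$$

Extend σx₁ and σx\* by zero beyond t = 1. The function σx₁ is a sum of n+1 trigonometric polynomials, each multiplied by a dilate of w, σw or σ·w(1−·). As in Section 6, Lemma 2 turns it, with negligible change, into an explicit sum f₀ of $kn^{O(1)}$ functions $e_z$.

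### 7.2 A comparison set

Put W = kn⁹. The following multiset is used only in the analysis.

**Lemma 6.** There is a multiset Z\* such that $\|A_{Z^*}(\sigma x^*)\|$ is negligible and

$$\sum_{z\in Z^*}\sqrt{\operatorname{Im}z}\le W.$$

It consists of n⁴ copies of the centre of each square in a family of Whitney squares of side at least 1. It lies in |Re z| ≤ N/2.

*Proof.* In (3), discard the part of μ₁ with Im z > n. On [0,3/5] this is a negligible change. What remains is at most CK²Me^{nt} for t ≥ 0. Multiply it by the approximation to σ from Lemma 2.

Up to a negligible error, σx\* is then $\int e_\zeta\,d\nu(\zeta)$, with $\|\nu\|\le C^{n^3}K^2M$. The nodes have the form z+il or $\bar z+il$, with n < l ≤ 2n³, and all have imaginary part at least 1.

Consider a cell of side y. Its nodes z+il are covered by O(1) Whitney squares of each side between y and 2y+2n³. Nodes $\bar z+il$ occur only if y ≤ n. They are covered by O(n) squares of each side between 1 and 2n³.

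The square roots of these sides sum to at most C(√y+n^{5/2}). Over all cells the sum is at most Ckn^{9/2}.

Take n⁴ copies of the centre of each square used. The bounds on the sum and the location follow. By (11), $|B_{Z^*}|\le2^{-n^4/2}$ on supp ν, which makes $\|A_{Z^*}\int e_\zeta\,d\nu\|$ negligible. ∎

### 7.3 The selection rule

Let f ≠ 0 be a finite combination of functions $e_z$. For a dyadic interval I with length y and centre s₀, define its *mass*

$$m_f(I)=\int_{\mathbb R}\frac{|\tilde f(s)|^2}{1+(s-s_0)^2/y^2}\,ds.$$

Comparing the kernels gives

$$\sum_{|I|=y}m_f(I)\le C\|f\|^2,\qquad m_f(I)\le2m_f(I')\quad(I\subset I').\tag{12}$$

The subharmonic function $|\tilde f|^2$ is bounded by its Poisson integral. So for ζ in the Whitney square with base I,

$$y\,|\tilde f(\zeta)|^2\le Cm_f(I).\tag{13}$$

**Select** the Whitney square with base I and side y if

$$I\subset[-N,N],\qquad y\ge n^{-9},\qquad m_f(I)\ge\frac{\sqrt y\,\|f\|^2}{Wn^5}.$$

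By (12), at most CWn⁵/√y squares of side y are selected. The mass condition alone forces y ≤ CW²n¹⁰ ≤ 2ⁿ.

**Lemma 7.** Let Y contain at least n points of each selected square. If $\|P_{Z^*}f\|\ge\|f\|/n$, then $\|P_Yf\|^2\ge n^{-5}\|f\|^2$.

*Proof.* Normalize ‖f‖ = 1. Write $B=B_{Z^*}$ and ζ = s+iη. Double integrals are over the upper half-plane. We have

$$|B'(\zeta)|\le\sum_{z\in Z^*}\frac{2\operatorname{Im}z}{|\zeta-\bar z|^2}.\tag{14}$$

Squares of side y ≥ 1 contribute at most Cn⁴/y to this sum. Also Σ Im z ≤ W². Together with the Schwarz–Pick lemma, these facts give

$$|B'(\zeta)|\le\min(Cn^4,\ 1/\eta,\ 2W^2/\eta^2).$$

The integral of the right side over η > 0 is at most Cn. Hence, for every H ∈ H²,

$$\iint|B'||H|^2\le Cn\int_{\mathbb R}|H|^2.\tag{15}$$

Let $h=P_{Z^*}f$, and write $\tilde h=Q/\prod(\zeta-\bar z)$. Let H be obtained from $\tilde h$ by conjugating the coefficients of Q. Then H ∈ H², and $\overline{\tilde h}=\bar BH$ on ℝ. Since $\tilde fH=O(|\zeta|^{-2})$, Green's formula gives

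$$2\pi\|h\|^2=\int_{\mathbb R}\bar B\tilde fH=2i\iint\overline{B'}\,\tilde fH.$$

By Cauchy–Schwarz and (15),

$$\iint|B'||\tilde f|^2\ge c\|h\|^2/n\ge cn^{-3}.\tag{16}$$

Three regions each contribute at most Cn⁻⁴ to this integral.

- The region η < n⁻⁸, because |B′| ≤ Cn⁴.
- The region |s| ≥ N, because there |B′| ≤ CW²/(N²+η²).
- The region where $|\tilde f(\zeta)|^2\le\eta^{-1/2}/(Wn^4)$. This follows from (14), Lemma 6 and the identity

$$\iint\frac{2\operatorname{Im}z}{|\zeta-\bar z|^2}\,\eta^{-1/2}\,ds\,d\eta=2\pi^2\sqrt{\operatorname{Im}z}.$$

So the remaining region Ω contributes at least cn⁻³. By (13), every point of Ω lies in a selected square. By (11), $|B_Y|^2\le2^{-n}$ on Ω. Now (10) and (15) give

$$cn^{-3}\le\iint_\Omega|B'||\tilde f|^2\le Cn\bigl(\|P_Yf\|^2+2^{-n}\bigr).$$

The lemma follows because n is large. ∎

### 7.4 The iteration

Start with Z = ∅. In round j = 0, …, n⁶−1, do the following.

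1. Put $f=A_Zf_0$. If f = 0, stop.
2. Select squares for f. In each selected square with base [py,(p+1)y], take the n points y(p + i + (jn+l)/n⁷), for 0 ≤ l < n. Let Y be the set of all these points.
3. If $\|f\|^2-\|A_Yf\|^2<n^{-5}\|f\|^2$, stop. Otherwise add Y to Z.

The points of the final Z are distinct. They lie on O(n) horizontal lines, and the line at height y carries at most $kn^{O(1)}/\sqrt y$ of them. Since y ≥ n⁻⁹,

$$\sum_{z\in Z}\bigl(1+\sqrt{\operatorname{Im}z}\bigr)\le kn^{O(1)}.\tag{17}$$

**Lemma 8.** The final Z satisfies

$$\|P_Zf_0-\sigma x^*\|\le(1+C/n)\|\sigma(x_1-x^*)\|+\text{negligible}.$$

*Proof.* Put $r=P_{Z^*}(\sigma x^*)$ and u = f₀−r. By Lemma 6, r differs negligibly from σx\*. By orthogonality,

$$\|P_Zf_0-r\|^2=\|P_Zu\|^2+\|A_Zr\|^2,\qquad\|u\|^2=\|P_Zu\|^2+\|A_Zu\|^2.$$

So it suffices to show that $\|A_Zr\|\le(1+C/n)\|A_Zu\|+\text{negligible}$. Put $f=A_Zf_0=A_Zr+A_Zu$.

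If f = 0 or all rounds were completed, then ‖f‖² ≤ e^{−n}‖f₀‖². The triangle inequality finishes this case.

Otherwise the algorithm stopped in step 3, and Lemma 7 gives $\|P_{Z^*}f\|<\|f\|/n$. Since $A_Z$ and $A_{Z^*}$ commute, $A_Zr$ lies in $\ker A_{Z^*}$, which is the range of $P_{Z^*}$. Therefore

$$\|A_Zu\|^2\ge\|f\|^2-\tfrac2n\|f\|\|A_Zr\|+\|A_Zr\|^2\ge(1-n^{-2})\|A_Zr\|^2.\qquad∎$$

### 7.5 Running time

Multiplication, multipoint evaluation and interpolation of polynomials of degree m take $m\log^{O(1)}m$ operations [GG, Chapters 8 and 10]. The same therefore holds for evaluating a sum of m simple fractions, or a product of m Blaschke factors, at m points.

Write $f=\sum_za_ze_z$, with distinct nodes. Applying $A_Y$ multiplies $a_z$ by $B_Y(z)$, so the number of terms never grows. The norm is given by $\|f\|^2=\sum_za_z\tilde f(z)$.

Partial fractions give $|\tilde f|^2=2\operatorname{Re}\Psi$ on ℝ, where

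$$\Psi(\zeta)=\sum_z\frac{i\,\overline{a_z\tilde f(z)}}{\zeta-\bar z}.$$

By the Poisson formula, $m_f(I)=2\pi y\operatorname{Re}\Psi(s_0+iy)$. Masses can thus be evaluated in batches in near-linear time.

To find the selected squares, descend the dyadic tree from [−N,0] and [0,N]. Discard any interval whose mass is below ‖f‖²/(Wn¹⁰). By (12), no selected base or ancestor of one is discarded, and at most CWn¹⁰ intervals survive at each level. There are O(log N) levels.

Finally, (10) shows that $\widetilde{P_Zf_0}$ and $\tilde f_0$ agree on Z. Interpolating the numerator and taking residues gives the coefficients in $P_Zf_0=\sum_{z\in Z}c_ze_z$. The total time is $k(n+\log N)^{O(1)}$.

### 7.6 Removing the damping

We first bound the coefficients $c_z$. Distinct z, z′ ∈ Z satisfy $|b_{z'}(z)|\ge n^{-7}/3$. Moreover,

$$1-|b_{z'}(z)|^2=\frac{4\operatorname{Im}z\operatorname{Im}z'}{|z-\overline{z'}|^2}.$$

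Points at height y are at least y/n⁷ apart, so these quantities sum to at most Cn⁷ over each of the O(n) lines. Hence

$$|B_{Z\setminus\{z\}}(z)|\ge\exp(-Cn^8\log n)\ge e^{-n^9}.$$

Applying the contraction $A_{Z\setminus\{z\}}$ to $P_Zf_0$ gives $|c_z|\,\|e_z\|\le e^{n^9}\|f_0\|$. It therefore suffices to approximate each $e_z$ on [0,1] to within $e^{-n^{10}}$. The next lemma is a trigonometric form of the classical square-root degree bound for the exponential function.

**Lemma 9.** Let 0 < y ≤ 2ⁿ and J = n¹⁰. There is a D = O(J+√(yJ)) such that e^{−yt} is within e^{−J} on [0,1] of a combination of the functions e^{imt/2}, |m| ≤ D. This combination can be computed in $D\log^{O(1)}D$ operations.

*Proof.* Put s = sin(t/2) ∈ [0,1/2], so that e^{−yt} = exp(−2y arcsin s). Let β = min(1/2, √(J/y)).

On and inside the ellipse s = (1+cosh(β+iθ))/4, we have |s| < 0.6 and Re s ≥ −β². The function Re arcsin s vanishes on the imaginary axis. Its derivative in Re s is positive and bounded on |s| < 0.6. Hence Re arcsin s ≥ −Cβ², and our function is at most e^{CJ} in the ellipse.

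Chebyshev interpolation of degree D therefore has error at most $4e^{CJ-\beta D}/(e^\beta-1)$ [Tr, Theorem 8.2]. Take D = ⌈C′J/β⌉ with C′ large.

A polynomial of degree D in sin(t/2) has the required form. Its coefficients are found by fast interpolation, evaluation at equally spaced t ∈ [0,4π), and an FFT. ∎

Apply Lemma 9 to each $e_z(t)=e^{it\operatorname{Re}z}e^{-t\operatorname{Im}z}$. By (17), we obtain a sum $x_L$ of $kn^{O(1)}$ exponentials with real frequencies that differs negligibly from $P_Zf_0$ on [0,1].

The same procedure applied to x₁(1−t) gives $x_R$, which approximates σ(t)x\*(1−t). Put

$$x_2(t)=\sigma(t)x_L(t)+\sigma(1-t)x_R(1-t).$$

By (2), pointwise Cauchy–Schwarz and Lemma 8, in L²[0,1],

$$\|x_2-x^*\|\le(1+C/n)\Bigl(\|\sigma\cdot(x_1-x^*)\|^2+\|\sigma(1-\cdot)\,(x_1-x^*)\|^2\Bigr)^{1/2}+\text{negligible}.$$

The square root equals ‖x₁−x\*‖, which is bounded by (9).

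Finally, the even 2-periodic extension of σ from [0,1] is Gevrey. By (1), trigonometric interpolation with O(n²) terms approximates it uniformly to within Ce^{−cn}. Substituting this approximation into x₂ makes a negligible change.

The result x♯ has $kn^{O(1)}$ real frequencies, and its error is at most (1+C/n)‖g‖ plus a negligible term. This completes the proof of Theorem 1. ∎
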